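\documentclass[conference]{IEEEtran}
\usepackage{cite}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\val}{\mathrm{val}}

\begin{document}
\title{The Rate-Distortion Region for the Two-Descriptions Problem Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A two-descriptions coding scheme is proposed in which one hash value serves two source positions. The scheme is shown to improve on the Zhang--Berger sum-rate by an arbitrarily large number of bits. It is then proved, for a family of memoryless sources, that every nearly optimal code determines permutations of the source positions which satisfy prescribed relations. Together with a known undecidability theorem for finite permutations, this shows that no algorithm approximates the optimal sum-rate to within one bit. Hence, for any number $L\geq 2$ of descriptions, the rate-distortion region has no single-letter or finite-letter characterization with computable cardinality bounds.
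\end{abstract}

\section{Introduction}
In multiple-descriptions (MD) source coding, one encoder maps a memoryless source to $L$ messages, called descriptions, and each decoder sees some of them. The problem is to find the rates at which every decoder can meet its own distortion constraint. For $L=2$ the rate-distortion (RD) region is known for the quadratic Gaussian source \cite{Oz}, when there is no excess sum-rate \cite{Ah}, and when one side decoder wants a fixed function of the source \cite{FY}. For general sources, El Gamal and Cover \cite{EGC} gave an inner bound, which Zhang and Berger (ZB) \cite{ZB} enlarged with a common layer. Layered random codes for larger $L$ were developed in \cite{VKG,CMS}. Shirani and Pradhan \cite{SP14} showed that linear codes outperform such schemes in examples with three and four descriptions, and they derived a general region from coset codes in \cite{SP18}. For $L=2$ the ZB region was first beaten by Brolin, Chen and Liu \cite{BCL}. They proved, with computer assistance, that its two-letter extension lowers the sum-rate of a ternary source by more than $1.2\times10^{-6}$ nats.

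Each of these improvements replaces an inner bound by a larger one. One would like the process to end in a computable description of the RD region, in the sense discussed by K\"orner \cite{Ko}. We prove that it cannot, already for $L=2$. We first give a simple example, with an analytic proof, in which the loss of the ZB scheme is unbounded. The gain comes from matching source positions in pairs and sending one hash value per pair. We then show that, for suitable sources, every nearly optimal code contains such matchings, and that the distortion functions can impose relations among them. Bowen, Chapman, Lubotzky and Vidick \cite{AL1,AL2} proved that no algorithm can estimate how well finite permutations can satisfy conditions of this kind. It follows that the optimal sum-rate cannot be estimated either.

Undecidability was known for exact questions on networks of unbounded size \cite{Li,KY}, and for channels with memory \cite{EP}. Here there are one encoder and three decoders, the source is memoryless, and even approximation is impossible. Our passage from entropies to permutations uses the linearity test of \cite{BLR,BCHKS}, and it is close in spirit to Farah's work on approximate Boolean homomorphisms \cite{Fa}. We also enlarge the source to turn a constraint into a rate penalty. A different enlargement serves a similar purpose in the counterexample to the optimality of Marton's bound \cite{HLL}.

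Section II recalls the ZB scheme. Section III presents the example. Section IV relates codes to permutations, and Section V proves that the RD region is not computable. Section VI concludes the paper, and the appendix contains four lemmas.

\section{The Zhang--Berger Scheme}
An \emph{instance} consists of a finite-alphabet memoryless source $X$ with rational probabilities, and a $\{0,1\}$-valued distortion function for each side decoder. An output with distortion zero is called \emph{valid}. Every source symbol has a valid output at each side decoder. The central decoder has Hamming distortion. Let $R^*$ be the infimum of $R_1+R_2$ over the rate pairs at which all three expected distortions can be made to tend to zero. Logarithms are binary.

\textbf{Single-Letter Bound:} The ZB scheme sends a common codeword on both descriptions and refines it separately on each. Its least sum-rate is
\begin{equation*}
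R_{ZB}=H(X)+\min\{I(W;X)+I(\hat X_1;\hat X_2|W)\}.
\end{equation*}
The minimum is over $W$ and valid outputs $\hat X_1,\hat X_2$, and $|\mathcal W|\leq|\mathcal X|+5$ suffices \cite{ZB}, \cite[Sec.~II]{BCL}.

\textbf{Multi-Letter Bound:} Let $R^{(n)}$ be $1/n$ times the same expression for the source $X^n$. Then $R^{(n)}\geq R^*$. Also, $R^{(n)}$ can be computed to any accuracy by a grid search.

Conversely, for every $\epsilon>0$ there are arbitrarily large $n$ and valid output sequences with
\begin{equation}\label{multi}
nH(X)+I(\hat X_1^n;\hat X_2^n)\leq n(R^*+\epsilon).
\end{equation}
To see this, take a code with small distortions. Append to each description the positions and source symbols at which its side decoder errs. Append the errors of the central decoder to description 1. The added entropy per symbol vanishes with the distortions. The new descriptions $M_1,M_2$ determine valid outputs, and $H(M_1)+H(M_2)=nH(X)+I(M_1;M_2)$. Data processing gives \eqref{multi}. In particular $R^*=\inf_nR^{(n)}$.

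\section{A Repetition Coding Example}
\subsection{Sources with Links}
Let $k$ be a large integer, and put
\begin{equation*}
\delta=k^4,\quad\sigma=k^6,\quad\ell=k^8,\quad\nu=k^{12}.
\end{equation*}
Fix a finite set $\cT$ of \emph{types}, a rational distribution $\mu$ on $\cT$, and \emph{links} $\tau=1,\dots,J$. Link $\tau$ comes with two sets $\cT_\tau^+,\cT_\tau^-\subset\cT$. A source symbol has an \emph{out-port} of link $\tau$ if its type is in $\cT^+_\tau$, and an \emph{in-port} of link $\tau$ if its type is in $\cT^-_\tau$. It may have both. Put $\delta_\tau=\tau\delta$.

All constants in $O(\cdot)$, and the required size of $k$, depend only on the types and links. They do not depend on $\mu$, $k$ or the blocklength $n$, and they can be computed by following the proofs.

A \emph{point} is a string of $\nu$ bits. A \emph{label} of link $\tau$ consists of two \emph{seeds} of $\sigma$ bits each and a \emph{payload}. The payload has $0$, $\ell$ or $2\ell$ bits, depending on $\tau$. For each link, Lemma \ref{hash} provides hash functions
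\begin{equation*}
h_\lambda:\{0,1\}^\nu\to\{0,1\}^{\nu-\delta_\tau},
\end{equation*}
indexed by the labels $\lambda$, each exactly $2^{\delta_\tau}$-to-one. The \emph{cell} $(\lambda,c)$ is the set $h_\lambda^{-1}(c)$.

\textbf{Source:} The symbol $X$ contains a type $T\sim\mu$. Given $T$, it contains the following independent uniform variables for each of its ports $p$:
\begin{itemize}
\item a string $Y_p$, with $\nu/k$ bits at an out-port and $\nu-\nu/k$ bits at an in-port;
\item a string $N_p$ of $\sigma$ bits;
\item a table $Z_p$, with an entry $Z_p(a)$ of $\nu^2$ bits for every point $a$.
\end{itemize}

\textbf{Decoder 1:} A valid output consists of $T$ and, for each port, a point $a_p$ and the entry $Z_p(a_p)$. The point must begin with $Y_p$ at an out-port, and end with $Y_p$ at an in-port.

\textbf{Decoder 2:} A valid output consists of $T$ and, for each port, a cell $(\lambda_p,c_p)$ and all entries of $Z_p$ \emph{outside} that cell. The first seed of $\lambda_p$ must equal $N_p$ at an out-port, and the second seed must equal $N_p$ at an in-port.

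If $a_p$ is not in the chosen cell, both decoders learn $Z_p(a_p)$, which wastes $\nu^2$ bits. So we may work with
\begin{equation*}
b_p=(\lambda_p,h_{\lambda_p}(a_p))
\end{equation*}
in place of $(\lambda_p,c_p)$. Lemma \ref{table} makes this precise. For a block of source symbols we write $A=(a_p)$ and $B=(b_p)$, where $p$ runs over the ports of all positions. Note that $b_p$ determines $a_p$ up to $\delta_\tau$ bits. Our benchmark for the sum-rate is
\begin{equation*}
R_0=H(X)+\sum_\tau\mu(\cT^+_\tau)(\nu-\delta_\tau).
\end{equation*}

The hash functions enter the converses through the following classification. Let $U_p$ be any random variable. Call port $p$ \emph{fresh} if $P(a_p|U_p)<2^{-\nu+\nu/k^2}$. By Markov's inequality,
\begin{equation}\label{fresh}
\Pr(p\text{ is fresh})\leq\frac{H(a_p|U_p)}{\nu(1-k^{-2})}.
\end{equation}
For each value of $U_p$, at most $2^{\nu-\nu/k^2}$ points fail to be fresh. Apply Lemma \ref{hash} to this set. It shows that a port which is not fresh is of one of two kinds, and we give priority to the first:
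\begin{itemize}
\item \emph{predicted}: $\lambda_p$ is on a list of at most $12k^2$ labels determined by $(a_p,U_p)$;
\item \emph{exposed}: $a_p$ is on a list of at most $12k^2$ points determined by $(b_p,U_p)$.
\end{itemize}
Naming the kind and the place on the list takes $O(\log k)$ bits.

\subsection{An Example with One Link}
Take two equally likely types and one link with no payload. Symbols of the first type have an out-port, and symbols of the second type have an in-port.

\begin{theorem}\label{ex1}
In this example $R^*\leq H(X)+(\nu-\delta)/2+1$.
\end{theorem}
\begin{IEEEproof}
\textbf{Encoding:} Pair the $r$th out-port $p$ of the block with the $r$th in-port $q$. Give both ports the point $a=(Y_p,Y_q)$ and the label $\lambda=(N_p,N_q)$. An unpaired port fills its point and label with zeros.

Description 1 carries the type sequence and all the $Y_p$. It also carries the entries of each $Z_p$ inside the cell of $a_p$, starting with $Z_p(a_p)$ and continuing in lexicographic order. Description 2 carries the type sequence, all the $N_p$, and the remaining table entries. It also carries one hash value $h_\lambda(a)$ for each pair and for each unpaired port.

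\textbf{Decoding:} Both side decoders know the pairing. Decoder 1 forms the points, and decoder 2 forms the labels and cells. The central decoder knows both and reassembles the tables.

For a typical type sequence, $o(n)$ ports are unpaired. The types are sent twice and every other source bit once. The hash values add $(\nu-\delta)/2+o(1)$ bits per symbol.
\end{IEEEproof}

\begin{theorem}\label{ex2}
In this example $R_{ZB}\geq H(X)+\nu/2-O(\log k)$. Hence $R_{ZB}-R^*\geq k^4/2-O(\log k)$, which is unbounded.
\end{theorem}
\begin{IEEEproof}
Take optimal $W,\hat X_1,\hat X_2$. We may assume $R_{ZB}\leq H(X)+\nu$. The type is a function of $X$ and of each output, so conditioning on it does not increase $I(W;X)+I(\hat X_1;\hat X_2|W)$. Fix the type and drop the index of the only port. The two lengths of $Y$ average to $\nu/2$. By Lemma \ref{table} it therefore suffices to prove
\begin{equation*}
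I(W;Y,N)+I(a;b|W)\geq H(Y)-O(\log k).
\end{equation*}

\textbf{Step 1:} Put $\Delta=I(W;N|Y)+H(a|Y,W)$. Since $Y$ is a function of $a$, the left side equals $H(Y)+\Delta-H(a|b,W)$. Classify the port using $U_p=W$. Let $f$ and $g$ be the probabilities that it is fresh and predicted. Then
\begin{equation*}
H(a|b,W)\leq\delta(f+g)+O(\log k).
\end{equation*}

\textbf{Step 2:} We have $H(N|a,W)\leq\sigma(1-g)+O(\log k)$. As $N$ is independent of $Y$, we also have $I(a,W;N)=I(a,W;N|Y)\leq\Delta$. Thus $\sigma g\leq\Delta+O(\log k)$.

\textbf{Step 3:} The string $Y$ has at most $\nu-\nu/k$ bits. So for each value of $W$, at most $2^{\nu-\nu/(2k)}$ points satisfy $P(a|Y,W)\geq2^{-\nu/(2k)}$. The fresh ones among them have total probability at most $2^{-\nu/(4k)}$. By Markov's inequality, the points that violate the condition have probability at most $2kH(a|Y,W)/\nu$. Hence $f\leq2k\Delta/\nu+2^{-\nu/(4k)}$.

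Steps 2 and 3 give $\delta(f+g)\leq\Delta+O(1)$, and the claim follows from Step 1.
\end{IEEEproof}

\section{Codes and Permutations}
\subsection{The Source of a Subgroup Test}
A \emph{subgroup test} \cite{AL1} consists of a finite set of generators, a finite set $\cK$ of words, and a function $v$ from subsets of $\cK$ to rationals in $[0,1]$. The letters of a word are the generators and their inverses. The function $v$ is the average of the challenges in \cite{AL1}. A \emph{finite action} assigns to each generator a permutation of a finite nonempty set $\Omega$. We write $iw$ for the image of $i\in\Omega$ under the word $w$, read from left to right. The value of the action is
\begin{equation*}
\frac1{|\Omega|}\sum_{i\in\Omega}v(\{w\in\cK:iw=i\}).
\end{equation*}
The supremum over all finite actions is the sofic value, denoted $\val$.

Without changing any value, we may assume that $\cK$ consists of nonempty words, not necessarily reduced. We may also assume that it contains $ss^{-1}$ for each letter $s$, and all nonempty prefixes of its words. We build a source with links from the test.

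\textbf{Types:} A type $t$ assigns to each $w\in\cK$ either $0$ or an ordered pair of distinct colours from $\{1,2,3\}$. We require $t(ss^{-1})=0$ for each letter $s$. Let $v(\mu)$ be the mean of $v(\{w:t(w)=0\})$ under $\mu$.

Given a finite action, colour the arcs $i\to iw$ with $iw\neq i$ so that consecutive arcs of each cycle of $w$ differ. Three colours suffice. The type of $i$ has $t(w)=0$ if $iw=i$. Otherwise $t(w)$ lists the colours of the arcs leaving and entering $i$. If $\mu'$ is the resulting distribution of types, then $v(\mu')$ is the value of the action.

\textbf{Registers:} The source symbol now contains two more independent uniform strings $x,y$ of $\ell$ bits. Decoder 2 must output them. It must also output $\ell$-bit strings $x^w$ for $w\in\cK$ and $y^s$ for each letter $s$. These are free to choose, except that $x^w=x$ whenever $t(w)=0$. For the empty word we put $x^\emptyset=x$.

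\textbf{Links:} There are two kinds, numbered together in any order. A valid output of decoder 2 must have the payloads given here.
\begin{itemize}
\item There is a \emph{word link} $[w,\kappa]$ for each $w\in\cK$ and each colour $\kappa$. It has an out-port when $t(w)=(\kappa,\cdot)$, with payload $x$. It has an in-port when $t(w)=(\cdot,\kappa)$, with payload $x^w$.
\item There is a \emph{step link} $\langle w,s\rangle$ whenever $ws\in\cK$, where $w$ may be empty. Every type has both of its ports. The payload is $(x^w,y)$ at the out-port and $(x^{ws},y^s)$ at the in-port.
\end{itemize}
Call $\mu$ \emph{balanced} if $|\mu(\cT^+_\tau)-\mu(\cT^-_\tau)|\leq1/\nu$ for every link.

\begin{theorem}\label{ach}
Let $\mu'$ be the type distribution of a coloured finite action. If $\|\mu-\mu'\|_1\leq1/\nu$, then $\mu$ is balanced and $R^*\leq R_0+O(1)$.
\end{theorem}
\begin{IEEEproof}
Balance holds because $\mu'(\cT_\tau^+)=\mu'(\cT^-_\tau)$.

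\textbf{Encoding:} Take $\lfloor n/|\Omega|\rfloor$ copies of the action. By a fixed rule, place as many source positions as possible on distinct vertices of their own type. For a typical type sequence, at most $n/\nu+o(n)$ positions are left over. Vertices that receive no position get all-zero source data. Set
\begin{equation*}
x^w_i=x_{iw^{-1}},\qquad y^s_i=y_{is^{-1}}.
\end{equation*}
In link $[w,\kappa]$, pair the out-port of $i$ with the in-port of $iw$. In link $\langle w,s\rangle$, pair the out-port of $i$ with the in-port of $is$. Paired ports have equal payloads, so we can give them a common point and label as in Theorem \ref{ex1}. A leftover position sets its free strings to zero and uses its own hash values. Form the descriptions as in Theorem \ref{ex1}, and add all $x_i,y_i$ to description 2.

\textbf{Decoding:} All decoders know the placement, and they proceed as before. The second copy of the types costs $O(1)$ bits per symbol. The hash values cost at most
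\begin{equation*}
\sum_\tau\mu'(\cT_\tau^+)(\nu-\delta_\tau)+O(1)=R_0-H(X)+O(1)
\end{equation*}
bits per symbol.
\end{IEEEproof}

\subsection{The Converse}
\begin{theorem}\label{conv}
If $\mu$ is balanced and $R^*\leq R_0+k^2$, then $\val\geq v(\mu)-O(1/k)$.
\end{theorem}
\begin{IEEEproof}
Steps 1--3 show that the code has almost no entropy to spare. Steps 4 and 5 extract a matching from each link. Step 6 assembles the matchings into an action.

For a family $z=(z_i)$ and a random set $S$ of indices, $z_S$ denotes $S$ together with $(z_i)_{i\in S}$. All index sets have $O(n)$ elements, so every random set has entropy $O(n)$.

\textbf{Step 1: Fixing the types.} Take valid outputs satisfying \eqref{multi} with $\epsilon=1$ and $n$ large. Both outputs determine the type sequence, so conditioning on it does not increase their mutual information. Typical sequences have probability close to one. Hence some type sequence $t_1,\dots,t_n$ has empirical distribution within $1/\nu$ of $\mu$ in $\|\cdot\|_1$, and conditional mutual information at most $n(R_0-H(X)+k^2+2)$. We condition on this sequence throughout.

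Let $\cP^+_\tau$ and $\cP^-_\tau$ be the out-ports and in-ports of link $\tau$. Let $\cP_\tau$ be their union, and let $m_\tau=|\cP^+_\tau|$. Then $|\cP^-_\tau|=m_\tau+O(n/\nu)$, and so $H(Y_{\cP_\tau})=\nu m_\tau+O(n)$. Lemma \ref{table} gives
\begin{equation}\label{budget}
I(A;B)\leq\sum_\tau m_\tau(\nu-\delta_\tau)+O(k^2n).
\end{equation}

Let $V_\tau$ consist of the points of links $1,\dots,\tau$. Let $\Delta_\tau$ be the conditional entropy of $V_\tau$ given the strings $Y_p$ of these links, with $\Delta_0=0$. Those strings are functions of $V_\tau$, so
\begin{equation}\label{incr}
H(a_{\cP_\tau}|V_{\tau-1})=\nu m_\tau+\Delta_\tau-\Delta_{\tau-1}+O(n).
\end{equation}
Since $H(A|B)=O(\delta n)$, inequality \eqref{budget} gives $\Delta_J=O(\delta n)$. Let $N$ collect all the $N_p$, $x_i$ and $y_i$. It is independent of the strings $Y_p$. Therefore
\begin{equation}\label{leak}
I(A;N)\leq\Delta_J=O(\delta n).
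\end{equation}

\textbf{Step 2: The basic inequality.} Let $U$ be any random variable, and let $S\subset\cP_\tau$ be a random set determined by $U$. Order the ports. Classify each $p\in S$, taking $U_p$ to be $U$ together with the points of the earlier ports of $S$. By Markov's inequality and the chain rule, the expected number of fresh ports is at most $H(a_S|U)/\nu+O(n/k^2)$. Let $D$ be the set of predicted ports.

Given $(B,U)$, we can specify the points of $S$ in order. A fresh or predicted port takes $\delta_\tau$ bits, and everything else takes $O(n\log k)$ bits in total. Given $(A,U)$, we can specify the labels in $D$ from their lists. Hence
\begin{align}
H(a_S|B,U)&\leq\frac{\delta_\tau}{\nu}H(a_S|U)+\delta_\tau\E|D|+O(k^2n),\label{basic}\\
H(\lambda_D|A,U)&=O(n\log k).\label{pred}
\end{align}

Now suppose that $U$ is a function of $(A,S)$. Then \eqref{pred} gives $H(N_D|A)=O(n\log k)$. On the other hand,
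\begin{equation*}
\sigma|\cP_\tau|-I(A;N)\leq H(N_D|A)+\sigma\E|\cP_\tau\setminus D|.
\end{equation*}
By \eqref{leak} we get $\E|D|=O(n/k^2)$. So in this case
\begin{equation}\label{basic2}
H(a_S|B,U)\leq\frac{\delta_\tau}{\nu}H(a_S|U)+O(k^2n).
\end{equation}

\textbf{Step 3: The inequality is tight.} Apply \eqref{basic2} with $S=\cP_\tau$ and $U=V_{\tau-1}$, and add over $\tau$. Use \eqref{incr} and
\begin{equation*}
\sum_\tau\tau(\Delta_\tau-\Delta_{\tau-1})=J\Delta_J-\sum_{\tau<J}\Delta_\tau.
\end{equation*}
The result is
\begin{equation*}
H(A|B)\leq\sum_\tau\delta_\tau m_\tau-\frac\delta\nu\sum_{\tau<J}\Delta_\tau+O(k^2n).
\end{equation*}
But $H(A)\geq\nu\sum_\tau m_\tau-O(n)$, so \eqref{budget} gives $H(A|B)\geq\sum_\tau\delta_\tau m_\tau-O(k^2n)$. Thus every $\Delta_\tau$ is $O(\nu n/k^2)$. Moreover, each of the $J$ inequalities we added is an equality up to $O(k^2n)$.

Fix a link, write $V=V_{\tau-1}$, and drop the index $\tau$ from $\cP_\tau$, $\cP_\tau^\pm$ and $m_\tau$. For a random set $S\subset\cP$ define
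\begin{equation*}
r(S)=\frac{H(a_S|V,S)}{\nu},\qquad u(S)=\frac{H(a_S|B,V,S)}{\delta_\tau}.
\end{equation*}
We have shown that $r(\cP)$ and $u(\cP)$ both equal $m+O(n/k^2)$. Apply \eqref{basic2} to $S$ with $U=(V,S)$, and to $\cP\setminus S$ with $U=(V,a_S)$. The sum of these two inequalities is tight, since $H(S)=O(n)$. Hence each of them is tight:
\begin{equation}\label{ur}
u(S)=r(S)+O(n/k^2).
\end{equation}
Also $I(Y_\cP;V)\leq\Delta_{\tau-1}$, because $Y_\cP$ is independent of the strings $Y_p$ of earlier links. Since $a_S$ determines $Y_S$, it follows that
\begin{equation}\label{ybound}
r(S)\geq\tfrac1k\E|S\cap\cP^+|+\big(1-\tfrac1k\big)\E|S\cap\cP^-|-O\big(\tfrac n{k^2}\big).
\end{equation}

\textbf{Step 4: Independent labels need independent points.} Let $\Lambda$ be the length of a label. We claim that for every fixed $S\subset\cP$,
\begin{equation}\label{lab}
H(\lambda_S|A)\leq\Lambda\,\big(r(S)+O(n/k)\big).
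\end{equation}
Classify the ports of $S$ again. This time let $U_p$ consist of $V$ and the variables $b_q$ of the earlier ports $q\in S$. Let $F$ and $G$ be the fresh and the exposed ports. We have
\begin{align*}
\sum_{p\in S}H(a_p|U_p)&\leq H(b_S|V)+\delta_\tau|S|\\
&\leq\nu r(S)+(\Lambda+\delta_\tau)|S|.
\end{align*}
So \eqref{fresh} gives $\E|F|\leq r(S)+O(n/k^2)$. The lists of the exposed ports are determined by $(B,V)$, so $u(G)=O(n/k^2)$. Then \eqref{ur} and \eqref{ybound} give $\E|G|=O(n/k)$.

Finally, $A$ and the earlier labels determine $U_p$. Given $A$, we can therefore specify the labels in order. This takes $\Lambda$ bits for each port of $F\cup G$, and $O(n\log k)$ further bits. This proves \eqref{lab}.

\textbf{Step 5: Each link defines a matching.} Write
\begin{equation*}
U\preceq U'\quad\text{if}\quad H(U|A,U')=O(\ell n/k),
\end{equation*}
and $U\equiv U'$ if both directions hold. This relation is transitive, and we chain it only a bounded number of times. Consider a family of $O(n)$ strings with a common length between $\ell$ and $3\ell$. Call it \emph{nearly uniform} if its entropy given $A$ equals its total length up to $O(\ell n/k)$. Lemma \ref{unif} lists the properties of such families. A \emph{uniform set} is a uniformly random subset, drawn independently of the source and the outputs.

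Suppose that the payloads at the out-ports of our link are nearly uniform. The seeds have only $O(\ell n/k^2)$ bits in total, so $\lambda_{\cP^+}$ is nearly uniform too. Let $S$ be a fixed subset of one of the sides $\cP^+$, $\cP^-$. Then
\begin{equation*}
r(S)\geq|S|-O(n/k).
\end{equation*}
For out-ports this follows from \eqref{lab} and Lemma \ref{unif}(a). For in-ports it follows from \eqref{ybound}.

Let $\cP'$ be the whole of the other side. Apply \eqref{basic} to $\cP'$ with $U=(V,b_S)$. By \eqref{ur} and the bound just proved, the left side of \eqref{basic} is
\begin{equation*}
\delta_\tau u(\cP')\geq\delta_\tau(m-O(n/k)).
\end{equation*}
On its right side,
\begin{align*}
H(a_{\cP'}|V,b_S)&\leq\nu\,(r(\cP)-r(S))+\delta_\tau|S|\\
&\leq\nu\,(m-|S|+O(n/k)).
\end{align*}
Call the set of predicted ports $\phi(S)\subset\cP'$. Since $U$ is a function of $(A,\lambda_S)$, the bounds \eqref{basic} and \eqref{pred} give
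\begin{equation}\label{phi}
\E|\phi(S)|\geq|S|-O(n/k),\qquad\lambda_{\phi(S)}\preceq\lambda_S.
\end{equation}

Taking $S=\cP^+$ and $S=\cP^-$ shows that $\lambda_{\cP^+}\equiv\lambda_{\cP^-}$. So $\lambda_{\cP^-}$ is nearly uniform as well, and Lemma \ref{match} applies. Let $z$ and $z'$ be the payloads at the out-ports and in-ports. We obtain a random one-to-one map $\pi$ from out-ports to in-ports, undefined at $O(n/k)$ ports on average, such that
\begin{equation}\label{link}
z'\equiv z,\qquad z'_{\pi(S)}\equiv z_S\ \text{ for a uniform set }S.
\end{equation}

\textbf{Step 6: The matchings form an action.} From now on $x$, $y$, $x^w$ and $y^s$ denote families indexed by the $n$ positions, and $S$ is a uniform set of positions. For random permutations, write $\rho\approx\rho'$ if they disagree at $O(n/k)$ positions on average. Their expected number of disagreements equals $4\E|\rho(S)\setminus\rho'(S)|$.

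By \eqref{leak} the family $(x,y)$ is nearly uniform. So Step 5 applies to every word link. For each $w\in\cK$, combine the maps of the three links $[w,\kappa]$ with the identity on $\{i:t_i(w)=0\}$. These four maps have disjoint domains and disjoint ranges. Complete their union to a permutation $\pi_w$, and let $\pi_\emptyset$ be the identity. By \eqref{link},
\begin{equation}\label{word}
x^w\equiv x,\qquad x^w_{\pi_w(S)}\equiv x_S.
\end{equation}
No position has both ports of $[w,\kappa]$. Hence, apart from $O(n/k)$ positions on average,
\begin{equation}\label{fix}
\pi_w(i)=i\iff t_i(w)=0.
\end{equation}

By \eqref{word} the family $(x^w,y)$ is nearly uniform. So Step 5 also applies to the step link $\langle w,s\rangle$. It gives $(x^{ws},y^s)\equiv(x^w,y)$, and a permutation $\rho=\rho_{w,s}$ with
\begin{equation}\label{step}
(x^{ws},y^s)_{\rho(S)}\equiv(x^w,y)_S.
\end{equation}
In particular $(x,y^s)$ is nearly uniform.

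First adjoin the whole family $x$ to both sides of \eqref{step}. This gives $(x,y^s_{\rho(S)})\equiv(x,y_S)$. The right side does not depend on $w$. Apply Lemma \ref{unif}(b) to the $2n$ strings of $(x,y^s)$. It shows that $\rho_{w,s}\approx\rho_s$, where $\rho_s=\rho_{\emptyset,s}$.

Next, we have $x^{ws}_{\rho(S)}\preceq(x^w,y)_S$ by \eqref{step}, and $x^{ws}_{\rho(S)}\preceq x^w$ by \eqref{word}. Lemma \ref{unif}(c), applied to the $2n$ strings of $(x^w,y)$, gives $x^{ws}_{\rho(S)}\preceq x^w_S$. The set $\pi_w(S)$ is also a uniform set, so we may substitute it for $S$:
\begin{equation*}
x^{ws}_{\rho(\pi_w(S))}\preceq x^w_{\pi_w(S)}\equiv x_S\equiv x^{ws}_{\pi_{ws}(S)}.
\end{equation*}
By Lemma \ref{unif}(b), $\pi_{ws}\approx\rho_{w,s}\circ\pi_w\approx\rho_s\circ\pi_w$.

By induction, $\pi_{s_1\cdots s_j}\approx\rho_{s_j}\circ\dots\circ\rho_{s_1}$ for every word of $\cK$. Since $\pi_{ss^{-1}}$ is the identity, $\rho_{s^{-1}}\approx\rho_s^{-1}$. Let each generator $s$ act on the $n$ positions by $\rho_s$. By \eqref{fix}, all but $O(n/k)$ positions $i$, on average, are fixed by exactly those $w\in\cK$ with $t_i(w)=0$. So some realization of this action has value at least $v(\mu)-O(1/k)$.
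\end{IEEEproof}

\section{Uncomputability of the RD Region}
We use the following theorem of Bowen, Chapman, Lubotzky and Vidick \cite[Sec.~7]{AL1}, whose proof is completed in \cite{AL2}. \emph{Given a subgroup test and a rational $\epsilon>0$, the task of finding a rational number within $\epsilon$ of $\val$ is at least as hard as the halting problem.} Theorems \ref{ex1}--\ref{conv} do not depend on it.

\begin{theorem}\label{main}
Fix any integer $g\geq1$. No algorithm takes an instance of the two-descriptions problem and returns a rational number within $g$ bits of $R^*$. This task is Turing equivalent to the halting problem.
\end{theorem}
\begin{IEEEproof}
Since $R^*=\inf_nR^{(n)}$, a halting oracle computes $R^*$ to any accuracy.

Conversely, suppose that we can estimate $R^*$ to within $g$. Take a subgroup test and $\epsilon>0$. Compute an integer $C\geq1$ that bounds the constants in Theorems \ref{ach} and \ref{conv}. Choose $k$ large enough for those theorems, with $C/k\leq\epsilon$ and $k^2\geq C+2g+2$. Find the hash functions by exhaustive search. List finitely many rational distributions on $\cT$ such that every distribution is within $1/\nu$ of one of them in $\|\cdot\|_1$.

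For each balanced $\mu$ on the list, build the instance of Section IV and estimate $R^*-R_0$ to within $g+1$. Accept $\mu$ if the estimate is at most $C+g+1$. Return the largest $v(\mu)$ among the accepted distributions.

By Theorem \ref{ach}, every coloured finite action has an accepted $\mu$ within $1/\nu$ of its type distribution. So the answer is at least $\val-1/\nu$. Every accepted $\mu$ satisfies $R^*\leq R_0+k^2$. So by Theorem \ref{conv} the answer is at most $\val+C/k$. We have found $\val$ to within $\epsilon$, and hence we can solve the halting problem.
\end{IEEEproof}

We now say which formulas this excludes. Consider a system of finitely many non-strict polynomial inequalities with rational coefficients. Its variables are the rates, the distortions, and the probabilities and joint entropies of a distribution on given finite alphabets. Such a system describes the RD vectors for which it has a solution. It can express Markov chains, blocks of several source symbols, and sums over finite fields. Codebook and binning rates can be removed by Fourier--Motzkin elimination. An \emph{effective characterization} is an algorithm which, given the source and the distortion functions, lists finitely many systems that together describe the RD region.

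\begin{corollary}
\begin{enumerate}
\item Let $j$ be any computable function from instances to positive integers, and let $g\geq1$ be an integer. Some instance has $R^{(n)}>R^*+g$ for all $n\leq j(\text{instance})$.
\item No algorithm produces, for every instance, a sequence of lower bounds on $R^*$ that converges to $R^*$.
\item For every $L\geq2$, the RD region of the $L$-descriptions problem has no effective characterization.
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
If the first claim failed, $\min_{n\leq j}R^{(n)}$ would estimate $R^*$ to within $g$. If the second failed, we could compute the lower bounds and the $R^{(n)}$ until they nearly meet. Both contradict Theorem \ref{main}.

For the third claim, give zero distortion functions to all decoders other than $\{1\}$, $\{2\}$ and $\{1,2\}$. The least sum-rate is still $R^*$. Suppose there is an effective characterization, and let $R<R^*$ be rational. No listed system has a solution with zero distortions and nonnegative rates of sum at most $R$. The variables range over a compact set, and the functions involved have computable moduli of continuity. So a sufficiently fine grid certifies that there is no solution. Running this search for all $R$ gives lower bounds that converge to $R^*$, contrary to the second claim.
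\end{IEEEproof}

\begin{remark}
The third claim covers the ZB region, the regions of \cite{SP14,SP18}, and any enlargement of them by finitely many random or algebraic codebooks. Once the auxiliary alphabets are given computable bounds, none of these can be the RD region for all sources.
\end{remark}

\section{Conclusion}
Repeating a hash value across source positions was shown to beat the ZB scheme by an unbounded amount. The same construction was used to prove that the optimal sum-rate for two descriptions cannot be approximated by any algorithm. Our sources have very large alphabets, and the gaps are small compared with $H(X)$. The results therefore leave open particular cases, such as the binary source with Hamming distortion. They also leave open whether $R^*$ can be approximated with small relative error, and whether it is an uncomputable number for some single instance.

\appendix
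\begin{lemma}\label{hash}
Let $\Lambda\leq3\ell$, and let $k$ be large in terms of $J$. There are $2^{\delta_\tau}$-to-one maps $h_\lambda:\{0,1\}^\nu\to\{0,1\}^{\nu-\delta_\tau}$, $\lambda\in\{0,1\}^\Lambda$, with the following property. For every set $\mathcal A$ of at most $2^{\nu-\nu/k^2}$ points, one can give each $a\in\mathcal A$ a list of at most $12k^2$ labels, and each cell a list of at most $12k^2$ points. For all $a\in\mathcal A$ and all $\lambda$, either $\lambda$ is on the list of $a$, or $a$ is on the list of the cell $(\lambda,h_\lambda(a))$.
\end{lemma}
\begin{IEEEproof}
This is the usual sparseness of small subgraphs of a random graph. Obtain the $h_\lambda$ from independent uniform permutations of $\{0,1\}^\nu$ by deleting the last $\delta_\tau$ bits. Join each point to the cells that contain it.

Let $1\leq s\leq2^{\nu-\nu/k^2}$ and $1\leq t\leq s2^\Lambda$. We bound the probability that some $s$ points and $t$ cells span at least $e=6k^2(s+t)$ edges. There are at most $2^{2\nu(s+t)}$ choices of the points and cells. There are then at most $\binom{s2^\Lambda}{e}\leq2^{(\Lambda+2)e}$ choices of $e$ pairs $(a,\lambda)$. All these pairs lead to chosen cells with probability at most
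\begin{equation*}
(t2^{\delta_\tau-\nu})^e\leq2^{(\Lambda+\delta_\tau-\nu/k^2)e}.
\end{equation*}
For large $k$ we have $2\Lambda+\delta_\tau+2\leq\nu/(2k^2)$. So the product of the three bounds is at most $2^{-\nu(s+t)}$. The sum over $s$ and $t$ is less than one. Fix maps for which none of these events occurs.

Consider a nonempty subgraph whose points lie in $\mathcal A$. If it has no isolated vertex, then $t\leq s2^\Lambda$, so its average degree is below $12k^2$. In either case it has a vertex of degree below $12k^2$. Start from the graph on $\mathcal A$ and all cells, and delete such vertices one at a time. List at each vertex the edges it has when it is deleted.
\end{IEEEproof}

\begin{lemma}\label{table}
Condition on a type sequence of length $n$. Let $W$ be arbitrary, and let $\hat X^n_1,\hat X^n_2$ be valid outputs with $I(W;X^n)+I(\hat X^n_1;\hat X^n_2|W)=O(\nu n)$. Then
\begin{equation*}
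I(A;B|W)\leq I(\hat X^n_1;\hat X^n_2|W)+O(n).
\end{equation*}
\end{lemma}
\begin{IEEEproof}
Let $G$ be the set of ports with $c_p\neq h_{\lambda_p}(a_p)$. Let $Q$ consist of $G$ and its points, so that $H(Q)=O(\nu n)$. Given $Q$, each output determines $Z^*=(Z_p(a_p))_{p\in G}$. Hence
\begin{align*}
I(\hat X^n_1;\hat X^n_2|W)+H(Q)&\geq H(Z^*|W,Q)\\
&\geq\nu^2\E|G|-I(W;X^n)-H(Q).
\end{align*}
The last step holds because the tables are uniform, and the entries other than $Z^*$ have entropy at most their expected length. Thus $\E|G|=O(n/\nu)$, and $H(B|\hat X_2^n)\leq O(n)+\nu\E|G|=O(n)$. Since $A$ is a function of $\hat X^n_1$, the claim follows.
\end{IEEEproof}

The last two lemmas use the notation of Step 5 in the proof of Theorem \ref{conv}.

\begin{lemma}\label{unif}
Let $z$ be a nearly uniform family of strings of length $\Lambda$, and let $S,S'$ be arbitrary random sets of indices.

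(a) $H(z_S|A)=\Lambda\E|S|+O(\ell n/k)$.

(b) If $z_S\preceq z_{S'}$, then $\E|S\setminus S'|=O(n/k)$.

(c) If $U\preceq z_S$ and $U\preceq z_{S'}$, then $U\preceq z_{S\cap S'}$.
\end{lemma}
\begin{IEEEproof}
The upper bound in (a) is a count of bits. The lower bound follows from $H(z|A)\leq H(z_S|A)+\Lambda\E|S^c|$. For (b), apply (a) to $S\cup S'$ and to $S'$. For (c), put $Q=(A,z_{S\cap S'})$. Then
\begin{equation*}
H(U|Q)\leq H(U|Q,z_S)+H(U|Q,z_{S'})+I(z_S;z_{S'}|Q).
\end{equation*}
The last term is $O(\ell n/k)$ by (a), because $|S|+|S'|=|S\cup S'|+|S\cap S'|$.
\end{IEEEproof}

\begin{lemma}\label{match}
Let $z$ and $z'$ be nearly uniform families with the same string length. Let their index sets satisfy $|\cP^-|=|\cP^+|+O(n/k)$. Suppose that for every fixed $S\subset\cP^+$ there is a random set $\phi(S)\subset\cP^-$ with
\begin{equation*}
\E|\phi(S)|\geq|S|-O(n/k),\qquad z'_{\phi(S)}\preceq z_S,
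\end{equation*}
with constants that do not depend on $S$. Then there is a random one-to-one map $\pi$ from a subset of $\cP^+$ to $\cP^-$, undefined at $O(n/k)$ indices on average, such that $z'_{\pi(S)}\equiv z_S$ for a uniform set $S$.
\end{lemma}
\begin{IEEEproof}
We may assume that $\cP^+$ is nonempty. Let $\omega$ denote the outcome of all the given random variables, including the sets $\phi(S)$. Call a random set \emph{small} if its expected size is $O(n/k)$.

\textbf{Step 1:} Let $S$ and $S'$ be fixed and disjoint, and put $G=\phi(S)\cap\phi(S')$. Then $z'_G\preceq z_S$ and $z'_G\preceq z_{S'}$. By Lemma \ref{unif}(c) and (a), $G$ is small.

Now split $\cP^+$ into eight fixed parts, possibly empty. Their images have small pairwise intersections, and total expected size at least $|\cP^-|-O(n/k)$. So outside a small set, each $j\in\cP^-$ lies in the image of exactly one part. Call this the part of $j$.

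Let $S$ be a union of parts. Its image has small intersection with the image of each part outside $S$. So, up to a small set, $\phi(S)$ is contained in the set of those $j$ whose part belongs to $S$. The latter set has expected size at most $|S|+O(n/k)$, because the other images account for the rest of $\cP^-$. Hence the two sets differ by a small set.

\textbf{Step 2:} Put $f_j(S)=-1$ if $j\in\phi(S)$, and $f_j(S)=1$ otherwise. Draw independent uniform sets $S_1,S_2,S_3$, and put $S_4=(S_1\cap S_3)\cup(S_2\setminus S_3)$. Apply Step 1 to the eight parts that they generate. For all $j$ outside a small set we obtain
\begin{align}
f_j(S_1\triangle S_2)&=f_j(S_1)f_j(S_2),\label{t1}\\
f_j(\cP^+\setminus S_1)&=-f_j(S_1),\label{t2}\\
f_j(S_4)&\in\{f_j(S_1),f_j(S_2)\}.\label{t3}
\end{align}
Let $\epsilon_j$ be the probability, given $\omega$, that one of these three conditions fails. Then $\E\sum_j\epsilon_j=O(n/k)$.

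Fix $\omega$ and $j$. Expand $f_j$ in the characters $\chi_\Gamma(S)=(-1)^{|S\cap\Gamma|}$, as in \cite{BCHKS}. Condition \eqref{t1} gives $\sum_\Gamma\hat f_j(\Gamma)^3\geq1-2\epsilon_j$. By Parseval's identity, some $\Gamma$ has $\hat f_j(\Gamma)\geq1-2\epsilon_j$. Thus $\chi_\Gamma$ disagrees with $f_j$ on at most a fraction $\epsilon_j$ of all sets. Every set in \eqref{t2} and \eqref{t3} is uniformly distributed, so $\chi_\Gamma$ fails each of these with probability at most $4\epsilon_j$.

If $\Gamma$ is empty, then $\chi_\Gamma$ always fails \eqref{t2}. If $|\Gamma|\geq2$, then $(S_1\triangle S_2)\cap\Gamma$ is nonempty and of even size with probability at least $1/4$. In that event $S_3$ contains an odd number of its elements with probability $1/2$, and then $\chi_\Gamma$ fails \eqref{t3}. So if $\epsilon_j<1/32$, the set $\Gamma$ has a single element, which we call $\gamma(j)$. Otherwise choose $\gamma(j)\in\cP^+$ arbitrarily.

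In both cases $f_j$ disagrees with $\chi_{\{\gamma(j)\}}$ on at most a fraction $32\epsilon_j$ of all sets. So for a uniform set $S$, the set $\phi(S)\triangle\gamma^{-1}(S)$ is small. Hence
\begin{equation}\label{dict}
z'_{\gamma^{-1}(S)}\preceq z_S.
\end{equation}

\textbf{Step 3:} It remains to show that $M=\cP^+\setminus\gamma(\cP^-)$ is small. Given $\omega$, the set $S\triangle M$ is uniformly distributed. So \eqref{dict} also holds with $S\triangle M$ in place of $S$. The two sets have the same preimage under $\gamma$, and their intersection is $S\setminus M$. Lemma \ref{unif}(c) gives $z'_{\gamma^{-1}(S)}\preceq z_{S\setminus M}$. By Lemma \ref{unif}(a),
\begin{equation*}
\tfrac12|\cP^-|\leq\tfrac12\big(|\cP^+|-\E|M|\big)+O(n/k).
\end{equation*}
Thus $M$ is small.

Let $\pi$ select one preimage of each element of $\gamma(\cP^-)$. Then $\pi(S)\subset\gamma^{-1}(S)$, so $z'_{\pi(S)}\preceq z_S$. By Lemma \ref{unif}(a), the two sides have the same entropy given $A$, up to $O(\ell n/k)$. The reverse relation follows.
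\end{IEEEproof}

\end{document}
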